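# The p-adic Beilinson formula for totally real fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove the p-adic analogue of Borel's regulator formula, as conjectured by Besser, Buckingham, de Jeu and Roblot, for every totally real field, every odd n ≥ 3 and every prime p. This computes exactly the determinant of the cyclotomic trace, viewed as a regulator following Geisser. We deduce that, for a fixed totally real field F and an odd prime p unramified in F, the p-part of Lichtenbaum's conjecture on ζ_F^*(1−n) holds for all but finitely many n.

## 1. Results

Let $F$ be a totally real field of degree $d$, with ring of integers $\mathcal O$ and discriminant $D$. Let $n\ge3$ be odd and let $p$ be a prime. Choose $\mathbb Z$-bases $a_1,\dots,a_d$ of $\mathcal O$ and $\xi_1,\dots,\xi_d$ of $K_{2n-1}(\mathcal O)/\mathrm{tors}$.

For $*\in\{\infty,p\}$, let $\sigma_1,\dots,\sigma_d$ be the embeddings of $F$ in $\mathbb R$, respectively $\overline{\mathbb Q}_p$, and put
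$$\sqrt D_*=\det(\sigma_ia_j),\qquad R_*=\det(\mathrm{reg}_*(\sigma_i\xi_j)).$$
Here $\mathrm{reg}_\infty$ is Beilinson's regulator and $\mathrm{reg}_p$ is the syntomic regulator, normalized as in [BBJR]. Borel [Bo] proved that
$$\zeta_F(n)\sqrt D_\infty=q_F\,R_\infty\qquad\text{for some }q_F=q_F(n)\in\mathbb Q^\times .$$

Put $E_p(s)=\prod_{\mathfrak p\mid p}(1-\mathrm{Nm}\,\mathfrak p^{-s})$. Throughout, $\lim_k$ denotes the $p$-adic limit along the positive odd integers $k=j!-n$, $j\to\infty$. The value of the $p$-adic $L$-function that we study is
$$\zeta_{F,p}(n):=L_p(n,\omega^{1-n},F)=\lim_k E_p(-k)\zeta_F(-k).$$

**Theorem A.** *For all $F$, $n$ and $p$ as above,*
$$\zeta_{F,p}(n)\sqrt D_p=q_F\,E_p(n)\,R_p .$$

This is parts (1) and (2) of [BBJR, Conjecture 2.17], a case of Perrin-Riou's $p$-adic Beilinson conjecture. The prime $p$ may be $2$ or ramified, and no conjecture of Leopoldt type is assumed. Part (3) of the conjecture says that both sides are nonzero. We do not prove it.

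For the application, let $p$ be odd and put
$$H^i=H^i(\mathcal O[1/p],\mathbb Z_p(n)),\qquad H^i_p=\bigoplus_{\mathfrak p\mid p}H^i(F_{\mathfrak p},\mathbb Z_p(n)).$$
Let $\mu_p$ be $|(H^1_p)_{\rm tors}|$ times the volume of the image of $H^1_p$ under the Bloch–Kato logarithm, where $\mathcal O\otimes\mathbb Z_p$ has volume $1$. Write $\sim$ for equality up to a $p$-adic unit.

**Theorem B.** *Let $p$ be odd and suppose $\zeta_{F,p}(n)\neq0$. For fixed $F$ and $p$, this excludes only finitely many odd $n$.*

*(a) The $p$-part of the Bloch–Kato Tamagawa number conjecture holds for $\zeta_F(n)$. That is, $q_FE_p(n)\sim\mu_p|H^2|/|H^2_p|$.*

*(b) If $p\nmid D$, the $p$-part of Lichtenbaum's conjecture holds for the leading coefficient at $1-n$:*
$$\frac{\zeta_F^*(1-n)}{(2\pi)^{d(1-n)}R_\infty}\sim\frac{|K_{2n-2}(\mathcal O)|}{|K_{2n-1}(\mathcal O)_{\rm tors}|}.$$

### Previous results

- The analogue of Theorem A at $n=1$ is Colmez's residue formula [Cz].
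- For $n\geq 3$, Theorem A was known when $F$ is abelian over $\mathbb Q$, through work of Coleman, Gros and Besser–de Jeu; see [BJ] and [BBJR]. The latter paper also checks nonabelian examples numerically.
- For general $F$, Iwasawa theory relates $\zeta_{F,p}(n)$ to $R_p$ up to a $p$-adic unit [KN, Ge]. This gives neither rationality nor a comparison with $\zeta_F(n)$. The paper [BHYY] expresses the $p$-adic $L$-values through polylogarithm classes, but not through $K_{2n-1}(F)$.
- For even $n$ there is no regulator, and the odd part of Lichtenbaum's conjecture follows from Wiles's main conjecture [Wi]. For odd $n$, the conclusions of Theorem B were known for abelian fields [HK1, BG], with no nonvanishing hypothesis. See [GGY] for recent computations.

To my knowledge, Theorems A and B are new for nonabelian $F$.

### Method

Theorem B uses Geisser's observation [Ge] that the cyclotomic trace $K_{2n-1}(\mathcal O)\otimes\mathbb Z_p\to TC_{2n-1}(\mathcal O;p,\mathbb Z_p)$ is a regulator. It is the localization map $H^1\to H^1_p$, so its determinant is $R_p/\sqrt D_p$. For Theorem A, we represent this determinant by a cohomology class of $SL_n(\mathcal O\otimes \mathbb Z_p)$, defined by $p$-adic integration over simplices. We then compare integration with counting lattice points, and evaluate on a global cycle. The boundary of the cycle is a sum over lines in $F^n$, and each line contributes a partial zeta value.

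The argument is a $p$-adic version of Siegel's mean value formula. Reading a residue as a $p$-adic volume goes back to Colmez [Cz]. The Eisenstein classes of §4 are variants of those of Sczech, Nori, [BKL] and [BCG], and a real analogue of the trivialization in Proposition 5(a) is due to Bismut–Lott [BL]. Inverting a prime to make invariant forms cohomologically nonzero was suggested by [BY].

## 2. Setting

Choose the basis $a_j$ so that $\sqrt D_\infty>0$. Fix a prime $\lambda\nmid p$ of $F$, with normalized absolute value $|\cdot|$. Put $\mathcal O'=\mathcal O[1/\lambda]$ and $\mathcal O_p=\mathcal O\otimes\mathbb Z_p$. Fix a totally positive $c\equiv1\bmod p^2$ that generates a positive power of $\lambda$.

Let $\mathcal K\subset SL_n(\mathcal O_p)$ be the principal congruence subgroup of level $p^2$. It is torsion-free. Put
$$\Delta=SL_n(\mathcal O')\cap\mathcal K,\qquad\Gamma=SL_n(\mathcal O)\cap\mathcal K .$$
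In $V=F^n$, put
$$v_0=(1,0,\dots,0),\quad T=p^2\mathcal O'^{\,n},\quad Z=v_0+T,\quad Z_0=v_0+p^2\mathcal O^n .$$
Note that $0\notin Z$.

For an $F$-vector space $W$, let $S(W)$ be the space of locally constant, compactly supported functions $W\otimes_F F_\lambda\to\mathbb Q$. Let $S^0(W)$ be the subspace of functions of integral zero. Write $S=S(V)$ and $S^0=S^0(V)$. Let $\varphi_0\in S$ be the characteristic function of $\mathcal O_\lambda^n$, and normalize $\int\varphi_0=1$. Scalars act by $([b]\varphi)(v)=\varphi(v/b)$. The operator $\langle c\rangle=|c|^{-n}[c]$ preserves the integral on $S$.

For an $F$-line $\ell\subset V$, define:

- $S^\ell\subset S^0$, the kernel of the map $S\to S(V/\ell)$ that integrates along $\ell$;
- $H_\ell$, the group of $g\in\Delta$ that act on $\ell$ by a totally positive scalar;
- $\Gamma_\ell$, the stabilizer of $\ell$ in $\Gamma$, together with $\Gamma_\ell^+=\Gamma\cap H_\ell$ and $i_\ell=[\Gamma_\ell:\Gamma_\ell^+]$.

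Cochains follow the sign conventions of differential forms, so $\langle dh,x\rangle=\langle h,\partial x\rangle$. Boundaries are oriented with the outward normal first. The linear dual of $M$ is written $M^*$.

### 2.1. Regulator classes

Let $X_1$ be the space of Euclidean metrics $y$ of determinant $1$ on $\mathbb R^n$. It carries the invariant forms $\beta_i=\mathrm{tr}((y^{-1}dy)^{2i-1})$. Put $X=\prod_\sigma X_1$ and $r=\dim X$. We use two known results.

**(R∞)** [Bo, Bu]. The algebra $H^*(SL(\mathcal O'),\mathbb Q)$ is exterior, with $d$ generators in each degree $2i-1$ for odd $i\ge3$. These are dual to $K_{2i-1}(\mathcal O)\otimes\mathbb Q$. Over $\mathbb R$, the classes $\beta_{i,\sigma}$ are such generators. On $K_{2n-1}$, the class $\beta_{n,\sigma}$ equals $\mathrm{reg}_\infty\circ\sigma$ times a nonzero constant depending only on $n$.

**(Rp)** [HK2, Ta1, Ta2]. For a compact $p$-adic Lie group, the map $f_1\otimes\dots\otimes f_j\mapsto df_1\wedge\dots\wedge df_j$ induces an injective ring homomorphism from locally analytic cohomology to Lie algebra cohomology. For $\mathbb K/\mathbb Q_p$ finite, $\mathrm{reg}_p$ is given by compatible locally analytic classes $b\in H^{2n-1}(GL_N(\mathcal O_{\mathbb K}),\mathbb K)$. The derivative of $b$ is a nonzero primitive class in $H^{2n-1}(\mathfrak{gl}_N,\mathbb Q)$, independent of $p$ and $\mathbb K$.

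Let $\alpha\in H^*(SL(\mathcal O'),\mathbb Q)$ be the product of all generators of degree less than $2n-1$. On $X$ we represent it by a nonzero real multiple of $\bigwedge_\sigma(\beta_{3,\sigma}\wedge\beta_{5,\sigma}\wedge\dots\wedge\beta_{n-2,\sigma})$.

Choose generators $x_j$ dual to the $\xi_j$, and put $\theta=x_1\cdots x_d\,\alpha$. This is a rational class of degree $r$. Since $\alpha$ annihilates the decomposable classes of degree $2n-1$, any classes $b_1,\dots,b_d$ of that degree satisfy
$$b_1\cdots b_d\,\alpha=\det(b_i(\xi_j))\,\theta .\tag{1}$$

### 2.2. Real volumes

Let $0\neq v\in\mathbb R^n$. The affine space $V_v^*=\{w:w(v)=1\}$ of covectors has a volume form $\mu_v$, defined by $d(w(v))\wedge\mu_v=dw_1\wedge\dots\wedge dw_n$. Let $X'$ be the space of conformal structures on $\mathbb R^n/\mathbb Rv$. Orient this quotient using $v$, and let $\mathrm{eu}$ be its Euler form on $X'$. Both $\mu_v$ and $\mathrm{eu}$ have even degree $n-1$.

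A metric is determined by $t=\|v\|^{-1}$, the orthogonal complement of $v$, and the quotient conformal structure. Thus
$$X_1=\mathbb R_{>0}\times V_v^*\times X'.$$
On the fibres over $V_v^*$, the form $\beta_i$ restricts to the corresponding form of $X'$. Hence $\mathrm{eu}\wedge\mu_v\wedge\beta_3\wedge\dots\wedge\beta_{n-2}$ is pulled back from $V_v^*\times X'$. It is a volume form there, by the known cohomology of the compact dual $SU(n-1)/SO(n-1)$. Similarly, $\beta_3\wedge\dots\wedge\beta_n$ is a volume form on $X_1$.

Taking the product over $\sigma$, each $0\ne v\in V$ gives a decomposition $X=\mathbb R_{>0}^d\times X_v$ and a volume form
$$\gamma_v=\bigwedge_\sigma\mathrm{eu}_\sigma\wedge\bigwedge_\sigma\mu_{\sigma v}\wedge\alpha$$
on $X_v$. Orient $X_v$ by $\gamma_v$, and $X$ by $dt_1\wedge\dots\wedge dt_d\wedge\gamma_v$. The latter orientation does not depend on $v$, because $SL_n(\mathbb R)$ is connected and transitive on nonzero vectors. With $\Gamma_v$ the stabilizer of $v$, put
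$$\rho(v)=\int_{\Gamma_v\backslash X_v}\gamma_v>0,\qquad \eta=\beta_{n,\sigma_1}\wedge\dots\wedge\beta_{n,\sigma_d}\wedge\alpha .$$

**Lemma 1.** *Let $\mathfrak a_v$ be the ideal generated by the coordinates of $v$. Then $v\mapsto\mathfrak a_v$ is a bijection from $\Gamma\backslash Z_0$ to the set of nonzero integral ideals prime to $p$. There is a constant $C_1\in\mathbb R^\times$, depending only on $n$, such that for all $v\in Z_0$,*
$$\int_{\Gamma\backslash X}\eta=C_1^d\,p^{2nd}D^{n/2}E_p(n)\zeta_F(n)\,\mathrm{Nm}(\mathfrak a_v)^n\rho(v).$$
*In particular, $\rho(v)=\mathrm{Nm}(\mathfrak a_v)^{-n}\rho(v_0)$.*

*Proof.* The group $SL_n$ and the stabilizer $G_v\cong SL_{n-1}\ltimes\mathbb G_a^{n-1}$ satisfy strong approximation and have Tamagawa number $1$ [We].

The finite adelic vectors of content $\mathfrak a$ that are congruent to $v_0$ modulo $p^2$ form one orbit of the closure $\overline\Gamma$. Strong approximation for $SL_n$ gives a rational vector in this orbit. Strong approximation for $G_v$ shows that its rational vectors form a single $\Gamma$-orbit. This proves the bijection.

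The adelic orbit has measure
$$p^{-2nd}\,\mathrm{Nm}(\mathfrak a)^{-n}\big(E_p(n)\zeta_F(n)\big)^{-1}.$$
Fix gauge forms over $\mathbb Q$ on $SL_n$ and $G_{v_0}$ whose quotient is the standard volume form on affine $n$-space, and transport the second one to $G_v$. Since both Tamagawa numbers are $1$, the ratio of the archimedean covolumes of $\Gamma$ and $\Gamma_v$ is $D^{n/2}$ divided by the orbit measure.

Passing from these Haar measures to $\eta$ and $\gamma_v$ contributes the same constant at each real place. The scalar in $\alpha$ cancels. So does the sign from regrouping factors by place, because $\beta_{n,\sigma}$ and $dt_\sigma$ both have odd degree, while $\mathrm{eu}_\sigma$ and $\mu_{\sigma v}$ have even degree. ∎

## 3. A cycle and its boundary

Let $H$ be $\Delta$, or a subgroup of finite index in $\Delta\cap Q$ for a parabolic $F$-subgroup $Q$. Call a $\mathbb Q[H]$-module *smooth* if every vector has a finite orbit under $\Gamma\cap H$. The modules $\mathbb Q[H/\Gamma']$, with $\Gamma'$ commensurable with $\Gamma\cap H$, are projective generators of the category of smooth modules. A *resolution* will mean a resolution by direct sums of these. The restriction of a resolution to a smaller group of this kind is again a resolution.

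Let $Q$ be the stabilizer of a flag $0=V_0\subset\dots\subset V_s=V$ with $s\geq2$, and put $k_i=\dim V_i/V_{i-1}$. Let $N$ be the intersection of $\Delta$ with the unipotent radical of $Q$, and suppose $N\subset H\subset \Delta\cap Q$. Let $\delta(g)$ be the $\lambda$-adic absolute value of the determinant of $\mathrm{Ad}(g)$ on the Lie algebra of the unipotent radical. Write
$$M_\delta=M/\langle gm-\delta(g)m:\ g\in H,\ m\in M\rangle .$$

**Lemma 2.** *(a) If $s\ge3$ and $\Pi$ is a resolution of an $H$-submodule of $S$, then $\Pi_\delta$ is acyclic.*

*(b) There is a polynomial $f$ over $\mathbb Q$ with $f(1)=1$ such that the following holds whenever $s=2$ and $H=\Delta\cap Q$. If $k_1>1$, then $f(\langle c\rangle)$ kills $S_\delta$. If $V_1=\ell$ is a line, then it kills $(S/S^\ell)_\delta$.*

*Proof.* The group $N$ is an increasing union of arithmetic subgroups of the unipotent radical. So taking $N$-coinvariants is exact on smooth modules. Also, $N$ is dense in the $F_\lambda$-points of the radical, whose orbits on $V_{i,\lambda}\setminus V_{i-1,\lambda}$ are the cosets of $V_{i-1,\lambda}$.

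Filtering $S$ by supports therefore filters $S_N$, with graded pieces $J_1,\dots,J_s$. Here $J_1=S(V_1)$. For $i>1$, integration along $V_{i-1}$ identifies $J_i$ with the functions in $S(V_i/V_{i-1})$ that vanish at $0$.

Split the flag. For $a\in\mathbb Z^s$ with $\sum k_ia_i=0$, let $g_a$ act by $c^{a_i}$ on the $i$-th summand. After replacing $a$ by a positive multiple, $g_a$ lies in $H$, and it is central modulo $N$. Put $b_j=\sum_{i\le j}k_ia_i$. Then
$$\delta(g_a)=|c|^{\sum_{j=1}^{s-1}(k_j+k_{j+1})b_j},\qquad g_a|_{J_i}=|c|^{\,b_{i-1}-a_i\dim V_{i-1}}\,[c]^{a_i},\tag{2}$$
where $[c]$ denotes the operator induced from $S$.

(a) Since $s\ge3$, for each $i$ we can choose $a\ne0$ with $a_i=0$ and all $b_j\ge0$. By (2), $g_a$ acts on $J_i$ by the scalar $|c|^{b_{i-1}}$, which differs from $\delta(g_a)$. The product over $i$ of the elements $g_a-|c|^{b_{i-1}}$ is central in $\mathbb Q[H/N]$ and kills $S_N$. It is therefore null-homotopic on the projective resolution $\Pi_N$. But it acts on $\Pi_\delta$ by a nonzero scalar.

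(b) Write $k=k_1$ and take $a=e(n-k,-k)$ with $e>0$. By (2), $\langle c\rangle^{a_1}$ acts on $(J_1)_\delta$ by $|c|^{en(n-k)(k-1)}$, and $\langle c\rangle^{a_2}$ acts on $(J_2)_\delta$ by $|c|^{enk(n-k)}$. When $k=1$, the second formula also holds on $(S/S^\ell)_\delta$.

These scalars differ from $1$, except for the first one when $k=1$. So each relevant module is killed by a polynomial in $\langle c\rangle$ that takes the value $1$ at $1$. Multiply these polynomials over the finitely many $\Gamma$-conjugacy classes of $Q$. ∎

Let $\overline X$ be the Borel–Serre partial compactification [BS]. It is a contractible real analytic manifold with corners, and $\Gamma\backslash\overline X$ is compact. Its open faces $\partial_QX$ have codimension $s-1$ and contractible closures.

For $\ell=Fv$, the face of the stabilizer of $\ell$ is
$$\partial_\ell X=Y\times X_v,\qquad Y=\mathbb R^d_{>0}/\mathbb R_{>0}.$$
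It lies at $t:=t_1\cdots t_d=\infty$. Orient $Y$ so that $dt$, followed by the orientation of $Y$, is the standard orientation of $\mathbb R_{>0}^d$. Then the boundary orientation of $\partial_\ell X$ is the product orientation.

From now on, $\ell$ runs through representatives of the finitely many $\Gamma$-orbits of lines. Call a linear functional $\Psi$ on $S(\ell)$, with values in a field of characteristic zero, *homogeneous* if $\Psi\circ[b]=|b|^n\Psi$ for all units $b\equiv1\bmod p^2$ of $\mathcal O'$.

**Proposition 3.** *There are classes $z\in H_r(\Delta,\mathbb Q)$ and $z_\ell\in H_{r-1}(H_\ell,S^\ell)$, and $\Gamma_\ell$-invariant functions $\psi_\ell\in S^\ell$, with the following properties.*

*(a) $\langle\eta,z\rangle=\int_{\Gamma\backslash X}\eta$.*

*(b) The connecting map of $0\to S^0\to S\to\mathbb Q\to0$ sends $z$ to the sum $\partial z$ of the images of the $z_\ell$ in $H_{r-1}(\Delta,S^0)$.*

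*(c) Let $\vartheta$ be an $H_\ell$-equivariant form on $\partial_\ell X$ that is the product of a functional $S^\ell\to\mathbb R$ and a $\Gamma_\ell^+$-invariant volume form of finite covolume. Then*
$$\langle\vartheta,z_\ell\rangle=i_\ell^{-1}\int_{\Gamma_\ell^+\backslash\partial_\ell X}\vartheta(\psi_\ell).$$

*(d) $\Psi(\psi_\ell|_\ell)=\Psi(\varphi_0|_\ell)$ for every homogeneous $\Psi$.*

*Proof.* **Test functions.** Put $\varphi=f(\langle c\rangle)\varphi_0$. It is $\Gamma$-invariant and has integral $1$. By Lemma 2(b), its class in $S_\delta$ is zero for every maximal $Q$ with $k_1>1$. For the stabilizer of $\ell$, its class is represented by some $\psi_\ell\in S^\ell$, which we average over $\Gamma_\ell$.

If $g$ acts on $\ell$ by $b$, then $\delta(g)=|b|^n$. So restriction to $\ell$, followed by a homogeneous functional, factors through $S_\delta$ and is invariant under $\langle c\rangle$. This proves (d).

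**Face chains.** Let $(H,\mathcal X)$ be $(\Delta,\overline X)$ or $(H_\ell,\overline{\partial_\ell X})$. Let $\mathrm{Ch}$ be the complex of compact subanalytic rational chains on $\mathcal X$, with chains identified under subdivision [KS, §9.2]. It resolves $\mathbb Q$.

An arithmetic subgroup $\Gamma'\subset H$ acts freely and properly on $\mathcal X$. Lifting a triangulation of the quotient shows that each $\mathrm{Ch}_j$ is free over $\mathbb Q[\Gamma']$, and that $(\mathrm{Ch}\otimes\mathbb Q[H/\Gamma'])_H$ is the chain complex of $\Gamma'\backslash\mathcal X$. Hence, for a resolution $\Pi$ of $M$, the total complex $(\mathrm{Ch}\otimes\Pi)_H$ computes $H_*(H,M)$.

Consider a face $\partial_QX$ of $\mathcal X$, allowing $Q=SL_n$ for the interior of $\overline X$, and let $m\in\Pi_j$. Choose $\Gamma'\subset\Gamma\cap Q\cap H$ of finite index fixing $m$, and a compact fundamental chain $\mathcal D$ for $\Gamma'$ on the closed face. Put
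$$[Q,m]=[\Gamma\cap Q:\Gamma']^{-1}\,\mathcal D\otimes m .$$
This does not depend on the choices. For $g\in H\cap Q$, the generalized index $[\Gamma':g\Gamma'g^{-1}]$ is $\delta(g)^{-1}$, by comparison of covolumes and the product formula. Thus $[Q,gm]=\delta(g)[Q,m]$.

For a summand $\mathbb Q[H/\Gamma']$ of $\Pi_j$, these elements span the space with basis the fundamental chains of the faces of $\Gamma'\backslash\mathcal X$. They therefore span a subcomplex. Filtered by the dimension of the faces, its graded pieces are shifts of the complexes $\Pi_\delta$ for the groups $H\cap Q$, one for each $H$-orbit of faces.

By Lemma 2(a), for $M=S$ or $M=S^\ell$, the part spanned by faces of dimension at most $r-2$ is acyclic.

**The cycles.** Take a resolution of $S^\ell$ and a $\Gamma_\ell^+$-invariant lift $m_\ell$ of $\psi_\ell$ to degree $0$. Let $Q_\ell$ be the stabilizer of $\ell$. The boundary of $[Q_\ell,m_\ell]$ lies in the acyclic part. So we can add terms on smaller faces to obtain a cycle $z_\ell$.

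Choose a short exact sequence of resolutions $0\to\Pi^0\to\Pi\to\Pi'\to0$ of $0\to S^0\to S\to\mathbb Q\to0$. Map the resolutions of the $S^\ell$ to $\Pi^0$. Let $m\in\Pi_0$ be a $\Gamma$-invariant lift of $\varphi$. Then
$$\partial[SL_n,m]=\sum_{Q\text{ maximal, modulo }\Gamma}[Q,m].$$
The subcomplex of proper faces has homology $\bigoplus_QS_\delta$ in degree $r-1$, where $Q$ runs over maximal parabolics modulo $\Delta$. By the choice of $\varphi$ and the $\psi_\ell$, the cycle $\partial[SL_n,m]-\sum z_\ell$ has class zero there. So there is a chain
$$\tilde z=[SL_n,m]+(\text{terms on proper faces})\qquad\text{with}\qquad\partial\tilde z=\sum_\ell z_\ell .$$
Its image in $(\mathrm{Ch}\otimes\Pi')_\Delta$ is a cycle $z$ satisfying (b).

Finally, a top-degree form of finite covolume is integrable on compact chains of $\mathcal X$. It therefore defines a cocycle on the total complex, supported on top-dimensional chains in resolution degree $0$. Restriction to the interior shows that this cocycle represents the usual class of the form. On $z$ and $z_\ell$ it sees only the leading terms. This gives (a) and (c). ∎

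## 4. Eisenstein classes

### 4.1. Counting lattice points

Let $W$ be $V$, or a line $\ell$ that meets $Z$. In the second case $\ell$ also meets $Z_0$, as one sees by multiplying by a power of $c$. Fix $v_\ell\in\ell\cap Z_0$ and use it to identify $\ell$ with $F$. Orient $W_{\mathbb R}=W\otimes_{\mathbb Q}\mathbb R$ using the order of the real embeddings.

Put $T_W=T\cap W$. Let $H$ be $\Delta$ if $W=V$. If $W=\ell$, let $H$ be the group $B_\ell\subset F^\times$ of scalars by which $H_\ell$ acts on $\ell$. The affine group $\widetilde H=T_W\rtimes H$ acts transitively on $Z\cap W$.

We use the following $\widetilde H$-modules $A_W$ over $\mathbb Q_p$. Their elements can be evaluated at points of $Z\cap W$.

- $A=A_V$ is the ring of rigid analytic functions on the open unit polydisc centred at $v_0$. Coordinates are taken with respect to a $\mathbb Z_p$-basis of $\mathcal O_p^n$.
- $A_\ell$ is the space of continuous functions on $(1+p^2\mathcal O_p)v_\ell$.

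Let $\mathcal E$ be a contractible free $\widetilde H$-complex. For one $v\in Z\cap W$, choose a Thom cocycle $\mathrm{th}_v$ of the pair $\mathcal E\times(W_{\mathbb R},W_{\mathbb R}\setminus v)$ that is invariant under the stabilizer of $v$. Transport it to the other points of $Z\cap W$, and define
$$\mathrm{cnt}_W(\varphi\otimes f)=\sum_{v\in Z\cap W}\varphi(v)f(v)\,\mathrm{th}_v .$$
The support of $\varphi$ meets $Z$ inside a translate of a lattice. So the sum is finite on each singular simplex.

This is an equivariant cocycle, and it vanishes on $\mathcal E\times\{0\}$ because $0\notin Z$. It defines a canonical relative class in
$$H^{\dim_{\mathbb Q}W}\big(\widetilde H,H;(S(W)\otimes A_W)^*\big).$$

**Lemma 4.** *(a) $H_*(T_W,S^0(W)\otimes A_W)=0$. Also $H_*(T\cap\ell,S^\ell\otimes A)=0$ for every line $\ell$.*

*(b) $H_j(T,S\otimes A)$ vanishes for $j\ne nd$. For $j=nd$ it is one-dimensional, generated by $[p^2\mathcal O^n]\otimes\varphi_0\otimes1$, where the bracket denotes the fundamental class of the lattice.*

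*Proof.* (a) Let $\Lambda'\subset\Lambda$ be lattices in $T_W$ with index prime to $p$. Let $M$ be the space of functions of mean zero on $\Lambda/\Lambda'$. After a finite extension of scalars, $M$ is a sum of nontrivial characters $\chi$ of order prime to $p$.

For each $\chi$, choose $a\in\Lambda$ with $\chi(a)\ne1$. Then $\chi(a)-1$ is a unit. If $\tau_a$ denotes translation on $A_W$, then $\tau_a-1$ is topologically nilpotent. So $\chi(a)\tau_a-1$ has a continuous inverse. Consequently,

$(*)$ the module $M\otimes A_W$, its dual and its continuous dual have vanishing $\Lambda$-homology and $\Lambda$-cohomology.

Statement $(*)$ also holds with $A_W$ replaced by the polynomials of bounded degree over any field of characteristic zero.

Now take $\Lambda=c^{-j}(W\cap p^2\mathcal O^n)$ and $\Lambda'=c^{2j}\Lambda$, and pass to the union over $j$. This gives the first claim. The second follows in the same way, since $S^\ell\cong S^0(\ell)\otimes S(V/\ell)$ with $T\cap\ell$ acting on the first factor only.

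(b) By (a), we may replace $S$ by $\mathbb Q$. For $\Lambda=c^{-j}p^2\mathcal O^n$, choose coordinates in which a basis of $\Lambda$ acts by the operators $\exp(p^2\partial_i)$. We have
$$\exp(p^2\partial_i)-1=p^2\partial_i\sum_{j\ge0}\frac{(p^2\partial_i)^j}{(j+1)!}.$$
For the Gauss norm of radius $\varrho\in(1/p,1)$, the $j$-th term of the sum has operator norm at most $(p\varrho)^{-j}$. So the sum is invertible. The Koszul complex of $\Lambda$ is therefore isomorphic to the de Rham complex of the open polydisc, whose only cohomology is the constants. Pass to the union over $\Lambda$. ∎

By (a) and the Hochschild–Serre spectral sequence, $H^*(\widetilde H,(S^0(W)\otimes A_W)^*)=0$. So on $S^0(W)\otimes A_W$ we can write $\mathrm{cnt}_W=-dh$, with $h$ unique up to a coboundary. The restriction of $h$ to $\mathcal E\times\{0\}$ is a cocycle. Its class is
$$\mathrm{Eis}_W\in H^{\dim_{\mathbb Q}W-1}\big(H,(S^0(W)\otimes A_W)^*\big).$$
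It depends only on the relative class of $\mathrm{cnt}_W$.

### 4.2. Comparison with integration

Let $\nu$ be the positive $\mathbb Q$-rational volume form on $V$ for which $\mathcal O^n$ has covolume $1$. Over $\mathbb R$ and over $\overline{\mathbb Q}_p$ it is given by the same formula:
$$\nu=(\sqrt D_*)^{-n}\bigwedge_{i=1}^d\sigma_i(dv_1\wedge\dots\wedge dv_n).\tag{3}$$

For $g_0,\dots,g_{nd}\in T\rtimes\Delta$ and $f\in A$, put
$$I(g_0,\dots,g_{nd})(f)=\int_{[g_0v_0,\dots,g_{nd}v_0]}f\,\nu .$$
The integral over the affine simplex is taken term by term. It converges, because the vertices are congruent to $v_0$ modulo $p^2$, while the integral of a monomial of degree $j$ over the standard simplex has denominator dividing $(j+nd)!$. Stokes' formula holds for polynomials, hence for all $f\in A$. So $I$ is a cocycle with values in $A^*$.

**Proposition 5.** *(a) For every $\xi\in H^{r-nd}(\Delta,A)$,*
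$$\langle\mathrm{Eis}_V\cup\xi,\partial z\rangle=p^{-2nd}\langle I\cup\xi,z\rangle .$$

*(b) Restrict $\mathrm{Eis}_V$ to the group $H_\ell$ and to $S^\ell\otimes A$. The result is zero if $\ell\cap Z=\emptyset$. Otherwise it is the pullback of $\mathrm{Eis}_\ell\cup\mathrm{eu}$ under restriction of functions to $\ell$, where $\mathrm{eu}$ is the Euler class of $(V/\ell)_{\mathbb R}$.*

*Proof.* (a) By Lemma 4(b), a class in $H^{nd}(T\rtimes\Delta,(S\otimes A)^*)$ is determined by its value on $[p^2\mathcal O^n]\otimes\varphi_0\otimes1$. The class $\mathrm{cnt}_V$ takes the value $1$ there. So does the class
$$I'(\varphi\otimes f)=p^{-2nd}\Big(\int\varphi\Big)I(f).$$
Write $dh=I'-\mathrm{cnt}_V$. On $S^0\otimes A$ we have $I'=0$, so $h$ defines $\mathrm{Eis}_V$. On the subgroup $\Delta$ the counting cocycle vanishes, so $dh=I'$. Now evaluate $d(h\cup\xi)=I'\cup\xi$ on a chain with coefficients in $S$ that lifts $z$.

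(b) Restrict to the group $(T\cap\ell)\rtimes H_\ell$ acting on $\mathcal E\times\ell_{\mathbb R}$. For $v\notin\ell$, the cocycle $\mathrm{th}_v$ restricts to zero. For $v\in\ell$, its class restricts to the Thom class of $v$ in $\ell_{\mathbb R}$ times the Euler class of the normal bundle. There is no sign, since $n-1$ is even.

So the relative class of $\mathrm{cnt}_V$ restricts to $0$ or to $\mathrm{cnt}_\ell\cup\mathrm{eu}$, respectively. By the second claim of Lemma 4(a), primitives on $S^\ell\otimes A$ are still unique up to coboundaries for this smaller affine group. This proves (b). ∎

### 4.3. The value on a line

Suppose $\ell$ meets $Z$. Let $U\subset U_\ell\subset\mathcal O^\times$ be the groups of scalars by which $\Gamma_\ell^+\subset\Gamma_\ell$ act on $\ell$. Both have finite index in $\mathcal O^\times$, and $[U_\ell:U]=i_\ell$. Let $[U]\in H_{d-1}(U,\mathbb Q)$ be the fundamental class of $U\backslash Y$.

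For $U_\ell$-invariant $\psi\in S(\ell)$, put
$$\zeta_\ell(\psi,s)=\sum_{a\in F^\times/U_\ell,\ av_\ell\in Z}\psi(av_\ell)\,|\mathrm{Nm}\,a|_\infty^{-s}.$$
Extend this to all $\psi$ by averaging over $U_\ell$. Write $\mathrm{Nm}^j\in A_\ell$ for the function $av_\ell\mapsto(\mathrm{Nm}\,a)^j$.

**Lemma 6.** *The limit $\Psi_\ell(\psi)=\lim_k\zeta_\ell(\psi,-k)$ exists and defines a homogeneous functional on $S(\ell)$. For $U_\ell$-invariant $\psi\in S^0(\ell)$,*
$$\langle\mathrm{Eis}_\ell,[U]\otimes\psi\otimes\mathrm{Nm}^{-n}\rangle=2^{-d}\,i_\ell\,\Psi_\ell(\psi).$$

*Proof.* Let $\psi\in S^0(\ell)$ be $U_\ell$-invariant. We first show that, for odd $k>0$,
$$\langle\mathrm{Eis}_\ell,[U]\otimes\psi\otimes\mathrm{Nm}^{k}\rangle=2^{-d}\,i_\ell\,\zeta_\ell(\psi,-k).\tag{4}$$
Choose $\Lambda$ and $M\ni\psi$ as in the proof of Lemma 4, so that the points being counted lie in $v_\ell+\Lambda$. By $(*)$, we may compute with the group $\Lambda\rtimes U$ and with polynomials of bounded degree. The left side of (4) is then rational, and we may compute it with real differential forms.

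Choose an even function $\kappa\in C_c^\infty(\mathbb R)$ of integral $1$. On $\ell_{\mathbb R}\times\mathbb R^d_{>0}$, with coordinates $(x_\sigma,t_\sigma)$, consider the closed equivariant form
$$\Theta(\psi\otimes f)=\sum_{v\in v_\ell+\Lambda}\psi(v)f(v)\bigwedge_\sigma\kappa\Big(\frac{x_\sigma-v_\sigma}{t_\sigma}\Big)\,d\Big(\frac{x_\sigma-v_\sigma}{t_\sigma}\Big).$$
On the slice $t=\varepsilon$, the wedge products are Thom forms with locally finite supports. For small $\varepsilon$ these supports miss $x=0$, because $|\mathrm{Nm}\,v|_\infty$ is bounded below on $v_\ell+\Lambda$. So $\Theta|_{t=\varepsilon}$ represents the relative class of $\mathrm{cnt}_\ell$.

Elements of $M$ have mean zero. Poisson summation therefore shows that $\Theta$ and its derivatives decay rapidly as $t\to\infty$, locally uniformly on $\ell_{\mathbb R}\times Y$. Hence
$$h=\int_\varepsilon^\infty\iota_{\partial/\partial t}\Theta\,dt$$
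satisfies $dh=-\Theta|_{t=\varepsilon}$.

The left side of (4) is thus the value at $s=0$ of the entire function
$$\int_{U\backslash\mathbb R^d_{>0}}t^{-s}\,\Theta(\psi\otimes\mathrm{Nm}^k)\big|_{x=0}.$$
At $x=0$, the $\sigma$-th factor of the term $v$ is $\kappa(v_\sigma/t_\sigma)(v_\sigma/t_\sigma)\,dt_\sigma/t_\sigma$. Since $k$ is odd, $\mathrm{sgn}(\mathrm{Nm}\,v)\,\mathrm{Nm}(v)^k=|\mathrm{Nm}\,v|_\infty^k$. For large $\mathrm{Re}\,s$, unfolding the integral therefore gives
$$\Big(\int_0^\infty\kappa(x)x^s\,dx\Big)^d\,i_\ell\,\zeta_\ell(\psi,s-k).$$
Evaluating at $s=0$ proves (4).

The counting cocycle takes values in finite sums of point evaluations, and these are continuous on $M\otimes A_\ell$. By $(*)$, it has a primitive with values in the continuous dual. Since $\mathrm{Nm}^k\to\mathrm{Nm}^{-n}$ uniformly on $1+p^2\mathcal O_p$, we may pass to the limit in (4).

Finally, $\zeta_\ell([b]\psi,-k)=|b|^{-k}\zeta_\ell(\psi,-k)$ for units $b\equiv1\bmod p^2$ of $\mathcal O'$. For arbitrary $\psi$, the function $(1-|c|^{-1}[c])\psi$ has mean zero, and $\lim_k(1-|c|^{-1-k})=1-|c|^{n-1}\ne0$. So the limit exists on all of $S(\ell)$, and it is homogeneous. ∎

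## 5. The p-adic regulator as an integral

For $g_i\in\mathcal K$, let $w_i$ be the first row of $g_i^{-1}$. As a function of $v$, the element $w_i(v)$ is a unit of $\mathcal O_p\otimes A$. Put $m=(n-1)d$ and
$$u(g_0,\dots,g_m)(v)=\int_{[w_0/w_0(v),\ \dots,\ w_m/w_m(v)]}\ \bigwedge_\sigma\mu_{\sigma v}.$$
This is the volume of a simplex in the $m$-dimensional affine space $\{w:w(v)=1\}$, that is, a determinant divided by $m!$. The product over $\sigma$ is defined over $\mathbb Q$, because its factors have even degree. Thus $u$ is an $m$-cocycle with values in $A$. The definition of $\mu_v$ gives
$$u(g_0,\dots,g_m)(av)=(\mathrm{Nm}\,a)^{-n}\,u(g_0,\dots,g_m)(v).\tag{5}$$

**Proposition 7.** *There is a constant $C_2\in\mathbb Q$, depending only on $n$, such that*
$$I\cup u\cup\alpha=C_2^d\,(\sqrt D_p)^{-n}R_p\,\theta\qquad\text{in }H^r(\Delta,\overline{\mathbb Q}_p).$$

*Proof.* The cocycle $u$ is a power series with bounded coefficients in $v-v_0$ and the entries of the $g_i-1$. So the estimate of §4.2 shows that $I\cup u$ is the restriction of an analytic cocycle on $\mathcal K$. We compute its derivative.

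Put $g_0=1$ and $g_i=\exp(\epsilon_1X_1)\cdots\exp(\epsilon_iX_i)$, with $X_i$ in the Lie algebra of $\mathcal K$. The determinant in $I$ is divisible by $\epsilon_1\cdots\epsilon_{nd}$. The determinant in $u$ is divisible by the product of the remaining $\epsilon_i$. So the coefficient of the product of all the $\epsilon_i$ is the product of the two linearized simplex volumes. By (3), its alternation is
$$(\sqrt D_p)^{-n}\bigwedge_{i=1}^d\sigma_i^*\varpi,\qquad \varpi=x_{11}\wedge x_{21}\wedge\dots\wedge x_{n1}\wedge x_{12}\wedge\dots\wedge x_{1n},$$
where the $x_{ij}$ are the matrix coordinates on $\mathfrak{sl}_n$.

The rational cochain $\varpi$ is the pullback of an invariant volume form on $SL_n/SL_{n-1}=\{(v,w):w(v)=1\}$. So it is closed and restricts to zero on $\mathfrak{sl}_{n-1}$.

The kernel of $H^{2n-1}(\mathfrak{sl}_n,\mathbb Q)\to H^{2n-1}(\mathfrak{sl}_{n-1},\mathbb Q)$ is spanned by the primitive class. Hence $[\varpi]$ is $C_2$ times the derivative of the class $b$ of (Rp), for a rational $C_2$ depending only on $n$. Differentiation is injective and multiplicative, so
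$$I\cup u=C_2^d\,(\sqrt D_p)^{-n}\,\sigma_1^*b\cup\dots\cup\sigma_d^*b .$$
On $\Delta$, each $\sigma_i^*b$ is the restriction of a class on $SL(\mathcal O')$. Now apply (1). ∎

## 6. Proof of Theorem A

**Proposition 8.** *The number $\rho(v_0)$ is rational, and*
$$p^{-2nd}\langle I\cup u\cup\alpha,z\rangle=2^{-d}\rho(v_0)\,\zeta_{F,p}(n).$$

*Proof.* By Propositions 3(b) and 5, the left side is
$$\sum_{\ell\cap Z\ne\emptyset}\langle\mathrm{Eis}_\ell\cup\gamma,z_\ell\rangle,\qquad\gamma=\mathrm{eu}\cup u|_\ell\cup\alpha .$$

Fix $\ell$. By (5), $\gamma$ is a class in $H^{r-d}(H_\ell,\mathbb Q\cdot\mathrm{Nm}^{-n})$. The cocycle $u(\cdots)(v_\ell)$ takes rational values on $H_\ell$, and it is obtained by integrating $\bigwedge_\sigma\mu_{\sigma v_\ell}$ over affine simplices. So over $\mathbb R$, the class $\gamma$ is represented by the equivariant form $\gamma_{v_\ell}\otimes\mathrm{Nm}^{-n}$.

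Put $M=S^0(\ell)\otimes\mathbb Q\cdot\mathrm{Nm}^{-n}$. Restricting functions to $\ell$, capping with $\gamma$ and pushing forward to $B_\ell$ turns $z_\ell$ into a class $z'_\ell\in H_{d-1}(B_\ell,M)$. It is characterized by $\langle\xi,z'_\ell\rangle=\langle\xi\cup\gamma,z_\ell\rangle$ for $\xi\in H^{d-1}(B_\ell,M^*)$. We claim that
$$z'_\ell=i_\ell^{-1}\rho(v_\ell)\ [U]\otimes\psi_\ell|_\ell\otimes\mathrm{Nm}^{-n}.\tag{6}$$

The group $B_0=B_\ell\cap\mathcal O^\times$ is free abelian of rank $d-1$ and has finite orbits on $M$. So $H_j(B_0,M)=\bigwedge^jB_0\otimes M^{B_0}$. The quotient $B_\ell/B_0$ is infinite cyclic. It has no nonzero invariants in $M^{B_0}$, because no nonempty compact open subset of $F_\lambda$ is mapped onto itself by a scalar of absolute value different from $1$. The Hochschild–Serre sequence now gives
$$H_{d-1}(B_\ell,M)=[U]\otimes M_{B_\ell}.$$

It therefore suffices to test (6) against the classes $\xi=\Psi\cdot\mathrm{vol}_Y$. Here $\Psi:M\to\mathbb R$ is a $B_\ell$-invariant functional and $\mathrm{vol}_Y$ is an invariant volume form on $Y$. The quotient $\Gamma_\ell^+\backslash\partial_\ell X$ fibres over $U\backslash Y$ with fibre $\Gamma_{v_\ell}\backslash X_{v_\ell}$. So Proposition 3(c) gives
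$$\langle\xi\cup\gamma,z_\ell\rangle=i_\ell^{-1}\,\Psi(\psi_\ell|_\ell\otimes\mathrm{Nm}^{-n})\,\rho(v_\ell)\int_{U\backslash Y}\mathrm{vol}_Y .$$
This proves (6) over $\mathbb R$.

The Tate integral $\psi\mapsto\int_{F_\lambda^\times}\psi(av_\ell)|a|^n\,d^\times a$ is homogeneous, and it is positive on $\varphi_0|_\ell$. By Proposition 3(d), $\psi_\ell|_\ell\otimes\mathrm{Nm}^{-n}$ is therefore nonzero in $M_{B_\ell}$. Since $z'_\ell$ is rational, $\rho(v_\ell)$ is rational and (6) holds over $\mathbb Q$. By Lemma 1, $\rho(v_0)$ is rational too.

By (6), Lemma 6 and Proposition 3(d), the line $\ell$ contributes $2^{-d}\rho(v_\ell)\Psi_\ell(\varphi_0|_\ell)$. By Lemma 1, the sum of these contributions is
$$2^{-d}\rho(v_0)\lim_k\sum_\ell\mathrm{Nm}(\mathfrak a_{v_\ell})^{k}\,\zeta_\ell(\varphi_0|_\ell,-k).$$
Grouping the vectors of $Z_0$ by the lines they span, and using Lemma 1 again,
$$\sum_\ell\mathrm{Nm}(\mathfrak a_{v_\ell})^{-s}\zeta_\ell(\varphi_0|_\ell,s)=\sum_{v\in\Gamma\backslash Z_0}\mathrm{Nm}(\mathfrak a_v)^{-s}=E_p(s)\zeta_F(s).$$
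So the limit is $\zeta_{F,p}(n)$. ∎

*Proof of Theorem A.* By (R∞) and (1), the class of $\eta$ is $R_\infty\theta$ times the $d$-th power of a nonzero constant depending only on $n$. Proposition 3(a), Lemma 1 and the definition of $q_F$ then give
$$\frac{\langle\theta,z\rangle}{\rho(v_0)}=C_3^d\,p^{2nd}D^{(n-1)/2}E_p(n)\,q_F,\tag{7}$$
with $C_3\in\mathbb R^\times$ depending only on $n$. The left side is rational. Taking $F=\mathbb Q$ shows that $C_3\in\mathbb Q$.

So (7) is an identity of rational numbers, and we may substitute it into Propositions 7 and 8. Since $(\sqrt D_p)^{n-1}=D^{(n-1)/2}$, we obtain
$$\zeta_{F,p}(n)\sqrt D_p=C^d\,q_FE_p(n)R_p,\qquad C=2C_2C_3\in\mathbb Q.\tag{8}$$
This holds for all $F$ and $p$, and $C$ depends only on $n$.

To find $C$, take $F=\mathbb Q$ and $p=3$. In this case (8) is known to hold with $1$ in place of $C$, by the abelian case [BBJR, Remark 2.21(3)]. Moreover $\zeta_{\mathbb Q,3}(n)\ne0$, because the von Staudt–Clausen theorem gives $|\zeta(-k)|_3\ge3$ for all odd $k>0$. Hence $C=1$. ∎

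## 7. Proof of Theorem B

The numbers $\zeta_{F,p}(n)$ are values of the finitely many functions $L_p(s,\omega^j,F)$ with $j$ even. Each is a nonzero Iwasawa function, apart from a possible pole at $s=1$. By Weierstrass preparation, each has finitely many zeros in $\mathbb Z_p$. This proves the assertion about exceptional $n$.

Suppose $\zeta_{F,p}(n)\ne0$. Then $R_p\ne0$ by Theorem A.

By the theorem of Rost and Voevodsky, $K_{2n-i}(\mathcal O)\otimes\mathbb Z_p\cong H^i$ for $i=1,2$ [Wb, VI.8]. For $i=1$ this isomorphism is the étale Chern character, up to sign. The group $H^1$ is torsion-free, since $F$ is real and $n$ and $p$ are odd.

Following [Ge, §4], identify the cyclotomic trace with the localization map $\mathrm{tr}:H^1\to H^1_p$. Its composite with the Bloch–Kato logarithm is $\mathrm{reg}_p$ [HK2, Ta2]. The determinant of this composite in the bases $\xi_j$ and $a_j$ is $R_p/\sqrt D_p$. So the cokernel of $\mathrm{tr}$ is finite, and
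$$|\operatorname{coker}\mathrm{tr}|\sim\mu_p\,R_p/\sqrt D_p .$$

When this cokernel is finite, Geisser's index formula [Ge, §4.1], a consequence of Poitou–Tate duality and the main conjecture [Wi], states that
$$|\operatorname{coker}\mathrm{tr}|\cdot|H^2|\sim|H^2_p|\cdot\zeta_{F,p}(n).$$
Substitute Theorem A and cancel $R_p/\sqrt D_p$. This gives (a).

If $p\nmid D$, then [BK, Theorem 4.2] and local duality give
$$\mu_p\sim((n-1)!)^{-d}\,E_p(n)\,|H^2_p|.$$
So (a) becomes $((n-1)!)^d\,q_F\sim|H^2|$. The functional equation gives
$$\frac{\zeta_F^*(1-n)}{(2\pi)^{d(1-n)}R_\infty}=\pm\Big(\frac{(n-1)!}{2}\Big)^dD^{n-1}q_F .$$
Since $p\nmid 2D$ and $K_{2n-1}(\mathcal O)$ has no $p$-torsion, (b) follows. ∎
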